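```latex
\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,algorithm,algpseudocode,fullpage,xspace}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\congc}{\textsf{CONGESTED CLIQUE}\xspace}
\newcommand{\MPC}{\textsf{MPC}\xspace}
\newcommand{\Shrink}{\textsc{Shrink}\xspace}
\newcommand{\Reroute}{\textsc{Reroute}\xspace}
\newcommand{\Sample}{\textsc{Sample}\xspace}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cC}{\mathcal C}
\newcommand{\E}{\mathbf E}

\title{\textbf{Deterministic, Constant-Round Minimum Cut\\ in the Congested Clique}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that an exact minimum cut of a weighted graph can be computed
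\emph{deterministically} in $O(1)$ rounds of the \congc. The previous constant-round
algorithms are \emph{randomized}, and they either return an approximation (Ghaffari and
Nowicki, PODC'18) or restrict the input, for instance to simple unweighted graphs (Ghaffari,
Nowicki and Thorup, SODA'20). For general weighted graphs, the best previous bound we know
of is $O(\log^2 n)$ rounds, also with randomization.

We build on the derandomized partitioning that Czumaj, Davies and Parter (PODC'20)
developed for coloring. We hash the nodes into bins and reroute the edges through one bin
at a time. This leads to a short list of contractions of the input, each of which can be
approximated on a single machine, and one of which preserves a minimum cut. We then recover
the exact answer from two batches of cut evaluations.
\end{abstract}

\section{Introduction}

This paper concerns the deterministic round complexity of the minimum cut problem in the
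\congc model of distributed computing.

The model was introduced by Lotker et al.\ \cite{LPPP05} for the minimum spanning tree
(MST) problem. A long line of work on that problem ended with Nowicki's deterministic
$O(1)$-round algorithm \cite{Now21}. In particular, one can decide in constant time, and
without randomness, \emph{whether} a graph is connected. The \emph{minimum cut problem}
asks \emph{how well} it is connected. Given an undirected graph $G=(V,E)$ with positive
edge weights, we must find a set $\emptyset\ne S\subsetneq V$ that minimizes the total
weight of the edges leaving $S$. For unweighted graphs this is the \emph{edge
connectivity} problem.

To our knowledge, no deterministic constant-round algorithm was known even for edge
connectivity, and no constant-round algorithm of any kind was known for exact minimum cut
in weighted graphs. Our main result answers both questions.

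\begin{theorem}\label{thm:main}
An \textbf{exact minimum cut} of an $n$-node graph with positive integer weights bounded by
$n^{O(1)}$ can be found \textbf{deterministically} in $\mathbf{O(1)}$ rounds of \congc.
All local computation takes polynomial time.
\end{theorem}

The main step is a deterministic substitute for random contraction. We write $w_G(S)$ for
the weight of the cut $S$, and say that a partition of $V$ \emph{respects} $S$ if $S$ is a
union of its parts.

\begin{theorem}\label{thm:contract}
If $G$ is connected and $n$ is sufficiently large, then in $O(1)$ deterministic rounds one
can compute at most $n^{0.01}$ pairs $(\cQ,J)$, each held by a single node, such that:
\begin{enumerate}
\item $\cQ$ is a partition of $V$ with at least two parts, and $J$ is a weighted graph
with $O(n)$ edges whose vertices are these parts;
\item $w_G(S)\le w_J(S)\le 1.01\,w_G(S)$ for every cut $S$ that $\cQ$ respects;
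\item every minimum cut of $G$ is respected by at least one of the partitions $\cQ$.
\end{enumerate}
\end{theorem}

\subsection{Model of computation}

There are $n$ nodes, one for each vertex of $G$, and each starts with its incident edges
and their weights. In a round, every node computes locally and then sends one \emph{word}
of $O(\log n)$ bits to each other node, whether adjacent or not. At the end, every node
must know the weight of the chosen cut and its own side of it.

Lenzen's routing scheme \cite{Len13} delivers, in $O(1)$ rounds, any set of messages in
which each node sends and receives $O(n)$ words. We may therefore think of $O(n)$
\emph{machines}, not tied to vertices, that exchange $O(n)$ words each per round. A
computation that needs few machines can be run in many copies side by side.

\subsection{Related work}

\subsubsection{State of the art for randomized minimum cut algorithms.}
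Ghaffari and Nowicki \cite{GN18} gave an $O(1)$-round $(1+o(1))$-approximation, which is
exact when the minimum cut has size $O(n^{1/3})$. They also gave exact algorithms taking
$O(\log^3 n)$ and $O(\log^2 n)$ rounds, based on random contraction \cite{KS96} and tree
packing \cite{Kar00} respectively. Ghaffari, Nowicki and Thorup \cite{GNT20} obtained
$O(1)$ rounds for simple unweighted graphs by random $2$-out contraction. For weighted
graphs there is an exact $O(1)$-round algorithm in the Massively Parallel Computation
(\MPC) model \cite{GN20}. It uses $\widetilde O(n)$ words per machine, so its direct
simulation in \congc loses polylogarithmic factors.

\subsubsection{State of the art for deterministic algorithms.}
Minimum cut has been derandomized in the sequential setting \cite{KT19,Li21,HLRW24}, and
there is recent progress in the cut-query model \cite{KM26}. In \congc, Korhonen
\cite{Kor16} showed how to discard all but $n^{1+\delta}$ edges in $O(1)$ rounds while
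keeping an MST, and Nowicki \cite{Now21} solved MST itself. Forster and de~Vos \cite{FV23}
compute spectral sparsifiers in $n^{o(1)}$ rounds. Censor-Hillel, Parter and Schwartzman
\cite{CPS17} brought the method of conditional expectations to the model. Czumaj, Davies
and Parter \cite{CDP20} used it to obtain $(\Delta+1)$-coloring in $O(1)$ rounds.

\subsection{Our approach}

The coloring algorithm of \cite{CDP20} hashes nodes into bins. It fixes the hash function
by conditional expectations, so that all but a few \emph{bad} nodes have their fair share
of neighbors in their bin. After a constant number of levels, every instance has linear
size and is collected on one machine. We follow this plan, but cuts raise a new
difficulty: the pieces are not independent instances and must be put back together. If we
sparsify the edges between each pair of bins and take the union, the average degree only
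drops to its square root. This gives $n^{1+\delta}$ edges in $O(1)$ rounds, but needs
$\Theta(\log\log n)$ repetitions to reach linear size.

We use the bins in a second way to get past this point. Group the edges at each vertex
into \emph{bundles} of equal-weight edges. If a bundle has its fair share of endpoints in
a bin, we route the whole bundle through one of these endpoints. The rerouted edges then
live on few vertices, and one further sparsification leaves only $n\log^{O(1)}n$ edges. No
cut becomes lighter. As we cycle through the bins and endpoints, each cut becomes heavier
by only a constant factor \emph{on average}, so we try all the choices in parallel. On so
sparse a graph, random contraction by a polylogarithmic factor needs only
$O((\log\log n)^2)$ random bits, and again we try them all. The result can be sparsified
onto one machine, which computes the contractions of Theorem~\ref{thm:contract}.

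Finally, sparsification loses exactness, and we cannot afford many copies of a dense
input. We show that $O(n^{1.68})$ exact evaluations of near-minimum cuts suffice, and that
they can be answered from $O(1)$ shared tables.

Several ingredients come from earlier work. Sparsifying between pairs of bins follows
Korhonen \cite{Kor16}. Attaching vertices to sampled neighbors is the star contraction of
Apers et al.\ \cite{AEG22}. Dominating a graph by simpler graphs that are accurate on
average is the viewpoint of R\"acke \cite{Rac08} and M\k{a}dry \cite{Mad10}. The use of
trees that cross a minimum cut only a few times is due to Karger \cite{Kar00}. The search
in Section~\ref{sec:search} adapts arguments from \cite{MN20,GMW21}; a few-round version
for cut queries appears in \cite{KK25}.

\section{Preliminaries}

We assume that $n$ exceeds a large constant, since otherwise $G$ can be collected in
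$O(1)$ rounds. We fix
\[
\delta=10^{-5},\qquad \Lambda=\lceil\log^3 n\rceil .
\]
We make no attempt to optimize constants.

\subsection{Communication in \congc}

Suppose that each of $O(n)$ machines holds $O(n)$ words. The following operations take
$O(1)$ rounds, and we use them without further comment.
\begin{itemize}
\item \emph{Sorting} the records \cite{Len13}.
\item Computing \emph{ranks, sums and minima} among the records with a common key, and
\emph{looking up} keys in a distributed table. After sorting, it suffices for each machine
to broadcast the partial results for its first and last key.
\item \emph{Copying} the contents of machines to other machines, each of which receives
$O(1)$ copies. A source spreads its words evenly over all nodes, which forward them.
\end{itemize}
Computations that run side by side share these operations by adding their names to the
keys. We also use the following result as a black box.

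\begin{lemma}[\cite{Now21}]\label{lem:mst}
A minimum spanning tree of a connected graph with $O(\log n)$-bit weights can be found
deterministically in $O(1)$ rounds of \congc.
\end{lemma}

\subsection{Hash functions and the method of conditional expectations}

For every power of two $b\le n$, there is an explicit family of functions
$h:V\to\{0,\dots,b-1\}$, indexed by $O(\log n)$-bit seeds, whose values are uniform and
pairwise independent \cite{Vad12}.

Suppose that a cost $q(h)$ is a sum of polynomially bounded integers, each computable by
one machine. As in \cite{CPS17,CDP20}, we can find $h$ with $q(h)\le\E[q]$ in $O(1)$
rounds. We fix the seed $\lfloor\frac12\log n\rfloor$ bits at a time. For each of the at
most $\sqrt n$ ways of extending the current prefix, every machine adds up its cost over
all seeds with that extension. We sum these numbers over the machines and keep the cheapest
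extension. We can run $O(\log n)$ such searches together.

\subsection{Cuts, sparsifiers and trees}

In all our graphs, loops are deleted and parallel edges are merged by adding their weights.
Let $\lambda(H)$ be the minimum cut weight of $H$, and let $\lambda=\lambda(G)$. We write
$H/\cP$ for $H$ with the parts of $\cP$ contracted, and identify its cuts with the cuts
that $\cP$ respects. A graph $H'$ \emph{$\rho$-approximates} $H$ if
$w_H(S)\le w_{H'}(S)\le\rho\,w_H(S)$ for all $S$.

\begin{lemma}[\cite{BSS12}]\label{lem:bss}
For every constant $\rho>1$, every graph on $N$ vertices is $\rho$-approximated by a
reweighted subgraph with $O(N)$ edges, which can be found deterministically in polynomial
time.
\end{lemma}

\begin{lemma}[\cite{KS96,VY92}]\label{lem:count}
For every constant $\alpha\ge1$, a connected graph $H$ on $N$ vertices has $N^{O(\alpha)}$
cuts of weight at most $\alpha\lambda(H)$. They can be listed deterministically in
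polynomial time.
\end{lemma}

The next lemma is a standard form of the tree packing bound.

\begin{lemma}\label{lem:tree}
Let $H$ be connected, and let $\cC$ be a multiset of cuts of weight at most
$\alpha\lambda(H)$. Let $c(e)$ count the members of $\cC$ that the edge $e$ crosses. Then a
minimum spanning tree $T$ of $H$ with respect to $c$ satisfies
$\sum_{e\in T}c(e)\le2\alpha|\cC|$.
\end{lemma}

\begin{proof}
For an integer $\theta\ge0$, let $q_\theta$ be the number of components formed by the edges
with $c(e)\le\theta$. Exactly $q_\theta-1$ edges of $T$ have $c(e)>\theta$. If
$q_\theta\ge2$, each component is a cut, so the edges with $c(e)>\theta$ weigh at least
$q_\theta\lambda(H)/2$ in total. Summing over $\theta$ gives
\[
\sum_{e\in T}c(e)=\sum_\theta(q_\theta-1)\le\frac{2}{\lambda(H)}\sum_e w_H(e)c(e)
=\frac2{\lambda(H)}\sum_{S\in\cC}w_H(S)\le2\alpha|\cC|.\qedhere
\]
\end{proof}

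\begin{corollary}\label{cor:trees}
For constant $\alpha\ge 1$, a machine that holds a connected graph $H$ on at most $n$
vertices can compute $O(\log n)$ spanning trees such that every cut of weight at most
$\alpha\lambda(H)$ is crossed by at most $\lfloor2\alpha\rfloor$ edges of one of them.
\end{corollary}

\begin{proof}
List these cuts by Lemma~\ref{lem:count} and apply Lemma~\ref{lem:tree}. The fraction of
them that are crossed more than $\lfloor2\alpha\rfloor$ times is at most the constant
$2\alpha/(\lfloor2\alpha\rfloor+1)<1$. Repeat with those that remain.
\end{proof}

\section{Contraction in \congc}

We now prove Theorem~\ref{thm:contract}. The algorithm is given below, and all iterations
of its loops run in parallel.

\begin{algorithm}[H]
\caption{\textsc{Contract}$(G)$}\label{alg:contract}
\begin{algorithmic}
\State Apply \Shrink to $G$ seventeen times, obtaining $G_1$.
\For{each $H\in\Reroute(G_1)$ and each power of two $\kappa$ from $1$ to the total weight of $G$}
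\For{each partition $\cP\in\Sample(H,\kappa)$}
\State Collect $H'=\Shrink(H/\cP)$ on one machine.
\State Compute trees of $H'$ by Corollary~\ref{cor:trees}, with $\alpha=71$.
\State Split the edges of each tree evenly into $t=\lceil n^\delta\rceil$ groups.
\For{each tree and each choice of $142$ of its groups}
\State Delete these groups; let $\cQ$ be the partition of $V$ given by the components.
\State If $\cQ$ has at least two parts, collect $(\cQ,\Shrink(G_1/\cQ))$ on one machine.
\EndFor
\EndFor
\EndFor
\end{algorithmic}
\end{algorithm}

\paragraph{Overview of the analysis of \textsc{Contract}.}
Section~\ref{sec:shrink} describes \Shrink, which reduces the number of edges and is most
effective when there are few vertices. Sections~\ref{sec:hash} and~\ref{sec:reroute}
describe \Reroute, which returns graphs with at most $n\Lambda$ edges.
Section~\ref{sec:sample} describes \Sample, which contracts such a graph to at most
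$n/\Lambda$ vertices, given a guess $\kappa$ for $\lambda$. In Section~\ref{sec:final} we
follow a fixed minimum cut through the algorithm and count the machines used.

\subsection{Sparsifying between pairs of bins}\label{sec:shrink}

\begin{lemma}\label{lem:shrink}
Let $H$ have $N\le n$ vertices and $M$ edges. In $O(1)$ rounds on $O(1+M/n)$ machines, we
can compute a graph $\Shrink(H)$ that $1.0001$-approximates $H$ and has
$O(N(1+\sqrt{M/n}))$ edges.
\end{lemma}

\begin{proof}
We may assume $M\ge1$. Let $k=\lceil\sqrt{M/n}\rceil$, which is at most $N$. Split the
vertices into $k$ bins of size at most $2N/k$. Group the edges by the bins of their two
endpoints, and cut each group into chunks of $n$ edges and at most one smaller chunk. There
are at most $k^2+M/n\le2k^2$ chunks, and each spans at most $4N/k$ vertices. Send each chunk
to a machine, which replaces it by $O(N/k)$ edges using Lemma~\ref{lem:bss} with
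$\rho=1.00001$. Cut weights add over the chunks, so the union is the required graph.

To keep weights short, suppose that those of $H$ are multiples of $\eta$, and round the new
weights up to multiples of $\eta/n^3$. A cut of weight zero in a chunk stays zero. Any
other cut weighs at least $\eta$ and gains at most $\eta/n^2$, which is within the claimed
factor.
\end{proof}

Calls to \Shrink are nested only $O(1)$ deep. Hence all weights in the paper are multiples
of $n^{-O(1)}$ and at most $n^{O(1)}$.

On $n$ vertices, \Shrink takes average degree $d$ to $O(1+\sqrt d)$. Since
$2^{-17}<\delta$, we obtain:

\begin{corollary}\label{cor:G1}
The graph $G_1$ has at most $n^{1+\delta}$ edges and $1.002$-approximates $G$.
\end{corollary}

We will need the connected components of many sparse graphs at once. The argument is
Nowicki's \cite{Now21}, and we include it in order to count the machines.

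\begin{lemma}\label{lem:components}
The components of a graph on $V$ with $M$ edges can be computed in $O(1)$ rounds on
$O(\log n+M/n)$ machines.
\end{lemma}

\begin{proof}
Order the vertices by degree, breaking ties by name. Each non-isolated vertex
\emph{points} to its largest neighbor and marks that edge. Each vertex $u$ that has a
neighbor not pointing to $u$ also marks the edge to one such neighbor. One machine collects
the at most $2n$ marked edges and computes their components, which we call \emph{clusters}.

Let $u$ be the largest vertex of a cluster. All neighbors of $u$ point to $u$. Otherwise $u$
would have marked an edge to a vertex that points to someone larger than $u$, and that
larger vertex would lie in the cluster. So a cluster has more vertices than the degree of
any of its members, and at most $n/D$ clusters contain a vertex of degree at least $D$.

For each power of two $D$, take the edges whose smaller endpoint degree lies in $[D,2D)$.
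There are at most $2nD$ of them, and after contracting the clusters they span at most $n/D$
vertices. \Shrink replaces them by $O(n/\sqrt D)$ edges with the same components. This is
$O(n)$ edges over all $D$, so one machine can finish.
\end{proof}

\subsection{Good and bad bundles, and the choice of hash functions}\label{sec:hash}

Round the weights of $G_1$ up to powers of two, and call the resulting graph $\hat G$. It
$2$-approximates $G_1$ and has $O(\log n)$ distinct weights. Let $D^*$ be the least power
of four that is at least $n^\delta$.

For each vertex $v$ and each weight, split the edges of that weight at $v$ into
\emph{bundles}. Form as many bundles of size $D^*$ as possible, and split the remainder
according to its base-four expansion. We call $v$ the \emph{owner} of these bundles. Every
edge lies in two bundles, one owned by each endpoint. The other endpoints of the edges in a
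bundle $\beta$ form a set $N(\beta)$ of $|\beta|$ distinct vertices.

There are at most $2n$ bundles of size $D^*$. For each smaller size, there are at most
three bundles per vertex and weight. So there is a bound $B=\Theta(n\log n)$ on the number
of bundles of any one size.

For each size $D\in\{1,4,16,\dots,D^*\}$, a hash function
$h_D:V\to\{0,\dots,\sqrt D-1\}$ assigns the vertices to $\sqrt D$ bins.

\begin{definition}[\textbf{Good and bad bundles}]
For a bundle $\beta$ of size $D$ and a bin $i$, let $N_i(\beta)=N(\beta)\cap h_D^{-1}(i)$.
The bundle is \emph{good for $i$} if $|N_i(\beta)|\ge\sqrt D/2$, and \emph{bad for $i$}
otherwise.
\end{definition}

\begin{lemma}\label{lem:hash}
In $O(1)$ rounds we can choose all the functions $h_D$ so that, for each $D$, there are at
most $4B$ pairs $(\beta,i)$ with $|\beta|=D$ and $\beta$ bad for $i$.
\end{lemma}

\begin{proof}
For a pairwise independent $h_D$, the variable $|N_i(\beta)|$ has mean $\sqrt D$ and
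variance at most $\sqrt D$. By Chebyshev's inequality, $\beta$ is bad for $i$ with
probability at most $4/\sqrt D$. There are at most $B\sqrt D$ pairs, so the expected number
of bad ones is at most $4B$. Store each bundle on a single machine. The number of bad pairs
is then a sum of local costs, and the method of conditional expectations applies.
\end{proof}

\subsection{Rerouting through a bin}\label{sec:reroute}

\begin{algorithm}[H]
\caption{$\Reroute(G_1)$}
\begin{algorithmic}
\State Form the bundles and choose the functions $h_D$ by Lemma~\ref{lem:hash}.
\For{each $z=(x,y)$ with $0\le x<\sqrt{D^*}$ and $0\le y<D^*$}
\State Assign to each bundle $\beta$ the bin $i=x\bmod\sqrt{|\beta|}$ and a \emph{hub} $u_\beta$:
\State \quad if $\beta$ is good for $i$, the element of $N_i(\beta)$ in position $y\bmod|N_i(\beta)|$;
\State \quad if $\beta$ is bad for $i$, the owner of $\beta$.
\State Join the owner of each $\beta$ to $u_\beta$ by a \emph{spoke} whose weight is the total weight of $\beta$.
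\State For each edge of $\hat G$, with bundles $\beta,\beta'$, add a \emph{link} $u_\beta u_{\beta'}$ of the same weight.
\State \quad The \emph{class} of this link is $\min(|\beta|,|\beta'|)$.
\State Apply \Shrink to each class of links, ignoring isolated vertices.
\State Let $H_z$ consist of the spokes and the outputs of these calls.
\EndFor
\State Return those graphs $H_z$ that have at most $n\Lambda$ edges.
\end{algorithmic}
\end{algorithm}

In the next two lemmas, expectations are over a uniformly random $z$. Since $\sqrt D$
divides $\sqrt{D^*}$, the bin assigned to the bundles of size $D$ is uniform.

\begin{lemma}\label{lem:stretch}
For every cut $S$, we have $w_{H_z}(S)\ge w_G(S)$ for all $z$, and
$\E[w_{H_z}(S)]\le35\,w_G(S)$.
\end{lemma}

\begin{proof}
Let $R_z$ be the graph of spokes and links before \Shrink is applied. Route each edge $vv'$
of $\hat G$, with bundles $\beta$ at $v$ and $\beta'$ at $v'$, along the walk
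$v,u_\beta,u_{\beta'},v'$. The total weight routed through a spoke or link equals its
weight. If $vv'$ crosses $S$, then so does some step of its walk. Hence
$w_{H_z}(S)\ge w_{R_z}(S)\ge w_{\hat G}(S)\ge w_G(S)$.

For the upper bound, fix a bundle $\beta$ of size $D$ and a vertex $u\in N(\beta)$. For $u$
to be the hub, the assigned bin must be $i=h_D(u)$, the bundle must be good for $i$, and $y$
must select $u$. Since $|N_i(\beta)|\le D^*$, at most $2D^*/|N_i(\beta)|$ values of $y$
select $u$. Therefore
\[
\Pr[u_\beta=u]\le\frac1{\sqrt D}\cdot\frac{2}{\sqrt D/2}=\frac4D .
\]
The spoke of $\beta$ weighs $D$ times as much as each edge of $\beta$. So its expected
contribution to the cut is at most four times the weight of the edges of $\beta$ that cross
$S$. Let $\sigma$ be the total weight of the spokes that cross $S$. Each edge lies in two
bundles, so $\E[\sigma]\le8\,w_{\hat G}(S)$.

If a link crosses $S$, then its original edge or one of its two spokes crosses $S$. So the
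links contribute at most $w_{\hat G}(S)+\sigma$, and $\E[w_{R_z}(S)]\le17\,w_{\hat G}(S)$.
The claim follows because $17\cdot2\cdot1.002\cdot1.0001<35$.
\end{proof}

\begin{lemma}\label{lem:size}
The expected number of edges of $H_z$ is $O(n\log^{2.5}n)$.
\end{lemma}

\begin{proof}
There are $O(B\log n)$ spokes. The hub of a bundle of size $D$ either lies in the assigned
bin or owns a bundle that is bad for that bin. By Lemma~\ref{lem:hash}, the expected number
of distinct such hubs is at most $(n+4B)/\sqrt D$.

Both ends of a link of class $D$ are hubs of bundles of size at least $D$. Summing a
geometric series, the links of class $D$ span $O(B/\sqrt D)$ vertices in expectation. For
every $z$ there are at most $BD$ such links. By Lemma~\ref{lem:shrink}, the expected number
of edges that replace them is
\[
O\Bigl(\frac B{\sqrt D}\Bigl(1+\sqrt{BD/n}\Bigr)\Bigr)=O(n\log^{1.5}n).
\]
There are $O(\log n)$ classes.
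\end{proof}

\begin{corollary}\label{cor:reroute}
\Reroute takes $O(1)$ rounds and returns $O(n^{1.5\delta})$ graphs $H$. Each has at most
$n\Lambda$ edges and satisfies $\lambda(H)\ge\lambda$. For every cut $S$, one of them has
$w_H(S)\le70\,w_G(S)$.
\end{corollary}

\begin{proof}
There are $(D^*)^{3/2}=O(n^{1.5\delta})$ values of $z$, and each needs $n^{\delta+o(1)}$
machines. By Markov's inequality, at most half of them have $w_{H_z}(S)>70\,w_G(S)$, and
only an $o(1)$ fraction give more than $n\Lambda$ edges.
\end{proof}

\subsection{Contracting by a polylogarithmic factor}\label{sec:sample}

\begin{lemma}\label{lem:sample}
Let $H$ be a graph on $V$ with at most $n\Lambda$ edges, and let $\kappa>0$. In $O(1)$
rounds on $n^{o(1)}$ machines, we can compute a list $\Sample(H,\kappa)$ of $n^{o(1)}$
partitions of $V$, each with between $2$ and $n/\Lambda$ parts. If $\lambda(H)\ge\kappa$,
then every cut $S$ with $w_H(S)\le140\kappa$ is respected by one of them.
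\end{lemma}

\begin{proof}
\emph{The algorithm.} Let $L=16\Lambda^2$. Place $\min(L,\lfloor Lw_H(e)/\kappa\rfloor)$
\emph{tokens} on each edge $e$, and give the tokens distinct names of $\ell=O(\log n)$
bits. We sample tokens using a standard small sample space (cf.\ \cite{AGHP92}). Take a
prime $\pi\in[600L\ell,1200L\ell]$, and read the name of a token as a polynomial $f$ over
$\mathbb F_\pi$ with $0/1$ coefficients and degree less than $\ell$. A \emph{seed}
$(a,b,\xi)\in\mathbb F_\pi^3$ \emph{chooses} the token if $af(\xi)+b\in\{0,\dots,\ell-1\}$.

Let $r=O(\log\Lambda)$, with a large enough constant. For each sequence of $r$ seeds, take
the edges that carry a token chosen by at least one of these seeds, and compute their
components by Lemma~\ref{lem:components}. Output the resulting partitions that have between
$2$ and $n/\Lambda$ parts. The number of sequences is
$\pi^{3r}=2^{O((\log\log n)^2)}=n^{o(1)}$.

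\emph{One seed.} A random seed chooses each token with probability $p=\ell/\pi$, which lies
between $1/(1200L)$ and $1/(600L)$. Two distinct polynomials agree at $\xi$ with
probability at most $p$, and when they disagree their tokens are chosen independently. So
any two given tokens are both chosen with probability at most $2p^2$.

Let $X$ be the set of tokens on the edges crossing $S$, so $|X|\le140L$. Consider any
partition that respects $S$ and has $q>n/\Lambda$ parts. At most $4n\Lambda/L<q/4$ parts
have more than $L/2$ boundary edges. Each of the other parts has at least $L/2$ tokens on
its boundary. Indeed, its boundary weighs at least $\kappa$, and either some boundary edge
has $L$ tokens or rounding loses less than one token per edge. At most $2|X|/(L/4)\le1120$
parts have more than $L/4$ tokens of $X$ on their boundary. Hence at least $q/2$ parts have
a set $Y$ of $L/4$ boundary tokens that is disjoint from $X$.

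For such a part, the probability that exactly one token of $Y$ and no token of $X$ is
chosen is at least
\[
|Y|\bigl(p-2p^2(|X|+|Y|)\bigr)\ge|Y|\,p/2\ge1/9600 .
\]
So some seed chooses no token of $X$, and chooses a boundary token of at least $q/19200$
parts. Merging parts along the edges it chooses gives a partition that still respects $S$
and has at most $(1-1/38400)q$ parts.

\emph{Many seeds.} Start from the partition into singletons and apply this step repeatedly.
Within $r$ steps, at most $n/\Lambda$ parts remain. Pad the sequence to length $r$ by
repeating its last seed. The partition for this sequence respects $S$, so it has at least
two parts and is output.
\end{proof}

\subsection{Finalizing the analysis: Proof of Theorem~\ref{thm:contract}}\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{thm:contract}]
We first check that everything we collect fits on a machine. The graph $H/\cP$ has at most
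$n/\Lambda$ vertices and $n\Lambda$ edges, so $H'$ has $O(n)$ edges by
Lemma~\ref{lem:shrink}. It is connected because $\lambda(H')\ge\lambda$. Each $\cQ$ has at
most $142\lceil n/t\rceil+1=O(n^{1-\delta})$ parts, so $J=\Shrink(G_1/\cQ)$ has
$O(n^{1-\delta/2})$ edges. This proves the first property. The second holds because
$1.002\cdot1.0001<1.01$.

The number of innermost iterations is
\[
O(n^{1.5\delta})\cdot O(\log n)\cdot n^{o(1)}\cdot O(\log n)\cdot t^{142}
\le n^{144\delta}\le n^{0.01}.
\]
Each needs $n^{\delta+o(1)}$ machines, and can compute its own $\cQ$ from a copy of $\cP$
and $H'$. So all iterations run side by side in $O(1)$ rounds.

Finally, fix a minimum cut $S$ of $G$. By Corollary~\ref{cor:reroute}, some $H$ has
$w_H(S)\le70\lambda$. Take the guess with $\kappa\le\lambda<2\kappa$. Then
$\lambda(H)\ge\kappa$ and $w_H(S)\le140\kappa$, so by Lemma~\ref{lem:sample} some $\cP$
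respects $S$. For this $\cP$ we have $w_{H'}(S)\le71\lambda\le71\lambda(H')$. By
Corollary~\ref{cor:trees}, one of the trees has at most $142$ edges crossing $S$. These
edges lie in at most $142$ groups, and deleting those groups gives a partition $\cQ$ that
respects $S$.
\end{proof}

\section{Exact Minimum Cut in \congc}

Theorem~\ref{thm:contract} determines $\lambda$ up to a factor of $1.01$. There can be
$\Theta(n^2)$ cuts this close to the minimum, and every edge of $G$ may affect which of them
is best. We first show how to evaluate polynomially fewer cuts exactly, and then show that
this many evaluations are enough.

\subsection{Evaluating many cuts exactly}

\begin{lemma}\label{lem:evaluate}
Suppose that each of at most $n^{0.68}$ machines holds $O(n)$ words describing a list of
$O(n)$ cuts $S$, all with $w_G(S)\le1.5\lambda$. Then in $O(1)$ rounds each of these
machines can learn $w_G(S)$ for every cut on its list.
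\end{lemma}

\begin{proof}
Let $\cC$ be the multiset of cuts not yet evaluated. We describe an $O(1)$-round phase that
evaluates all but a $4n^{-0.1}$ fraction of $\cC$. Initially $|\cC|=O(n^{1.68})$, so $17$
phases suffice.

\emph{Choosing a tree.} Split the edges of $G_1$ into $\lceil n^\delta\rceil$ blocks of at
most $n$ edges. For each list and each block, one machine counts how many unevaluated cuts
of the list are crossed by each edge of the block. Summing over the lists gives the numbers
$c(e)$ of Lemma~\ref{lem:tree}. Compute a minimum spanning tree $T$ of $G_1$ with respect to
$c$ by Lemma~\ref{lem:mst}, and send it to all nodes. Every $S\in\cC$ has
$w_{G_1}(S)\le2\lambda(G_1)$. By Lemma~\ref{lem:tree} and Markov's inequality, at most
$4n^{-0.1}|\cC|$ of these cuts are crossed by more than $n^{0.1}$ edges of $T$. We evaluate
all the others.

\emph{Building a table.} Root $T$. For an edge $e\in T$, let $b_e\in\{0,1\}^V$ indicate the
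subtree below $e$, and assign $e$ to the node at its lower end. Let $\mathbf L$ be the
Laplacian matrix of the original graph $G$. Node $v$ knows row $v$ of $\mathbf L$, so it can
send $(\mathbf Lb_e)_v$ to the node of each $e\in T$. That node then computes
$b_f^{\top}\mathbf Lb_e$ for all $f\in T$.

\emph{Reading the table.} Replacing $S$ by its complement if necessary, assume that $S$ does
not contain the root. For an edge $e\in T$ crossing $S$, let $\sigma_e=1$ if its lower end
is in $S$, and let $\sigma_e=-1$ otherwise. Telescoping along the path from the root to any
vertex shows that $\mathbf 1_S=\sum_e\sigma_eb_e$, where the sum is over these crossing
edges. Hence
\[
w_G(S)=\mathbf 1_S^{\top}\mathbf L\mathbf 1_S
=\sum_{e,f}\sigma_e\sigma_f\,b_f^{\top}\mathbf Lb_e ,
\]
which involves at most $n^{0.2}$ table entries. Copy each list to $\lceil n^{0.3}\rceil$
helper machines, each responsible for $O(n^{0.7})$ of its cuts. There are $O(n^{0.98})$
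helpers, and each looks up $O(n^{0.9})$ entries. They return the values to the owner of the
list.
\end{proof}

\subsection{Searching the cuts that cross a tree twice}\label{sec:search}

Let $\tilde\lambda$ be the least value of $\lambda(J)$ over the pairs $(\cQ,J)$ of
Theorem~\ref{thm:contract}. Then $\lambda\le\tilde\lambda\le1.01\lambda$.

\begin{definition}[\textbf{Light and admissible cuts}]
A cut $S$ of $J$ is \emph{light} if $w_J(S)\le1.01\tilde\lambda$, and \emph{admissible} if
$w_J(S)\le1.1\tilde\lambda$.
\end{definition}

A machine that holds $J$ and $\tilde\lambda$ can test both conditions. We will only
evaluate admissible cuts, and these satisfy the weight bound of Lemma~\ref{lem:evaluate}.

Fix a pair $(\cQ,J)$ and a spanning tree $T$ of $J$, and let $s=\lceil n^{2/3}\rceil$. Two
distinct edges $e,f$ split $T$ into three pieces: the side $A$ of $e$ that does not contain
$f$, the side $C$ of $f$ that does not contain $e$, and the middle piece $S(e,f)$. We call
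$A$ and $C$ the \emph{far sides}, and measure their sizes in vertices of $J$. Up to
complementation, $S(e,f)$ is the only cut that is crossed by $e$, $f$ and no other edge of
$T$.

\begin{lemma}\label{lem:smallside}
At most $4sn$ of the light cuts $S(e,f)$ have a far side of size at most $s$.
\end{lemma}

\begin{proof}
Let $w_J(A,C)$ be the weight of the edges between $A$ and $C$. If $S(e,f)$ is light, then
\[
w_J(A)+w_J(C)-2w_J(A,C)=w_J(S(e,f))\le1.01\lambda(J).
\]
Both $w_J(A)$ and $w_J(C)$ are at least $\lambda(J)$. Therefore
$2w_J(A,C)\ge w_J(A)-0.01\lambda(J)\ge0.99\,w_J(A)$, and so $w_J(A,C)>w_J(A)/3$.

Now fix $e$ and $A$, which can be done in fewer than $2n$ ways. The sets $C$ that arise from
light cuts $S(e,f)$ form a laminar family, and by the last inequality no three of them are
pairwise disjoint. So the family has at most two minimal members, and is a union of two
chains. A chain contains at most $s$ sets of size at most $s$.
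\end{proof}

Call an edge of $T$ \emph{central} if both of its sides have more than $s$ vertices. If both
far sides of $e,f$ have more than $s$ vertices, then $e$ and $f$ are central. An edge lying
between two central edges is central, so the central edges form a subtree. The sides that
contain its leaves are disjoint, so it has at most $n/s$ leaves. It therefore splits into at
most $2n/s$ paths whose inner vertices have degree two in the subtree. Cutting these paths
further gives at most $3n/s$ \emph{segments} of at most $s$ edges each.

\begin{lemma}\label{lem:monge}
Given two distinct segments, a machine holding $J$, $T$ and $\tilde\lambda$ can ask for the
$G$-weights of $O(n)$ admissible cuts, in two batches, with the following guarantee. For
every light cut $S(e,f)$ with $e$ in the first segment and $f$ in the second, one of the
answers is at most $w_G(S(e,f))$.
\end{lemma}

\begin{proof}
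Inner vertices of segments have degree two in the central subtree, so the two segments lie
on a common path of $T$. Number their edges $e_1,e_2,\dots$ and $f_1,f_2,\dots$, in each case
moving away from the other segment. Write $S_{ij}=S(e_i,f_j)$ and $W_{ij}=w_G(S_{ij})$. For
$i<i'$ and $j<j'$, the sets $S_{ij'}$ and $S_{i'j}$ have intersection $S_{ij}$ and union
$S_{i'j'}$. Cut weight is submodular, so
\[
W_{ij}+W_{i'j'}\le W_{ij'}+W_{i'j}.
\]
In particular, $W_{ij'}<W_{ij}$ implies $W_{i'j'}<W_{i'j}$. Hence the column of the leftmost
minimum of row $i$ is nondecreasing in $i$.

Let $I$ be the set of rows that contain a light cut. Any minimum of such a row has
$G$-weight at most $1.01\tilde\lambda$. Its $J$-weight is thus at most
$1.01^2\tilde\lambda$, so it is admissible.

In the first batch, take the first row of $I$, the last, and every $\lceil\sqrt s\rceil$-th
one in between, and ask for all their admissible entries. These $O(s^{3/2})$ answers
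determine the leftmost minima of the chosen rows. In the second batch, consider each
remaining row of $I$. Ask for its admissible entries in the interval of columns spanned by
the leftmost minima of the chosen rows just before and just after it. The intervals for
different gaps overlap only at their ends, and each gap has $O(\sqrt s)$ rows. So this batch
also has $O(s^{3/2})=O(n)$ entries. The two batches together contain a minimum of every row
of $I$.
\end{proof}

\subsection{Finalizing the analysis: Proof of Theorem~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The graph $G_1$ has the same components as $G$, and we find them by
Lemma~\ref{lem:components}. If there is more than one, we output any of them as a cut of
weight zero. Otherwise we apply Theorem~\ref{thm:contract} and compute $\tilde\lambda$.

For each pair $(\cQ,J)$, apply Corollary~\ref{cor:trees} to $J$ with $\alpha=1.01$. This
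gives $O(\log n)$ trees such that every light cut of $J$ is crossed at most twice by one of
them. For each of these trees $T$, copy $\cQ$, $J$, $T$ and $\tilde\lambda$ to $O(n^{2/3})$
\emph{workers}, with the following tasks.
\begin{itemize}
\item One worker for each pair of distinct segments runs Lemma~\ref{lem:monge}.
\item The other workers share out the light cuts that are crossed once by $T$, together
with the light cuts $S(e,f)$ that have a far side of size at most $s$ or have $e$ and $f$ in
the same segment. By Lemma~\ref{lem:smallside} there are $O(sn)=O(n^{5/3})$ such cuts, so
each worker asks for $O(n)$ of them.
\end{itemize}
There are $O(n^{0.01}\cdot\log n\cdot n^{2/3})\le n^{0.68}$ workers, and each cut they ask
for is described by at most two edges of $T$. Two calls to Lemma~\ref{lem:evaluate}
therefore answer everything. A worker with the least answer sends that answer and its cut to
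all nodes.

Every answer is the exact weight of a cut of $G$, so it is at least $\lambda$. Conversely,
let $S$ be a minimum cut. Some $\cQ$ respects $S$, and then
$w_J(S)\le1.01\lambda\le1.01\tilde\lambda$, so $S$ is light. Hence one of the trees of $J$
crosses $S$ at most twice. Either $S$ is asked for directly, or $S=S(e,f)$ for edges in two
distinct segments and Lemma~\ref{lem:monge} yields an answer of at most $\lambda$. So the
output is a minimum cut.

The algorithm has a constant number of deterministic steps. Each takes $O(1)$ rounds and
polynomial local time.
\end{proof}

\section{Conclusions}

We have shown that exact minimum cut in weighted graphs has constant deterministic round
complexity in \congc. Derandomized partitioning into bins, introduced in this form for
coloring, yields sparse graphs that dominate every cut and are accurate on average. Trying
all of them in parallel takes the place of random sampling.

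The constants in our analysis are very large, and a simpler algorithm would be welcome. Our
exact evaluation step also communicates $\Theta(n^2)$ words even when the input is sparse.
We leave open whether the same round complexity can be achieved deterministically in
linear-space \MPC with total space close to the size of the input.

\begin{thebibliography}{99}

\bibitem{AGHP92} N.~Alon, O.~Goldreich, J.~H{\aa}stad, and R.~Peralta.
Simple constructions of almost $k$-wise independent random variables.
\emph{Random Structures \& Algorithms}, 3(3), 1992.

\bibitem{AEG22} S.~Apers, Y.~Efron, P.~Gawrychowski, T.~Lee, S.~Mukhopadhyay, and
D.~Nanongkai. Cut query algorithms with star contraction. In \emph{FOCS}, 2022.

\bibitem{BSS12} J.~Batson, D.~A. Spielman, and N.~Srivastava.
Twice-Ramanujan sparsifiers. \emph{SIAM Journal on Computing}, 41(6), 2012.

\bibitem{CPS17} K.~Censor-Hillel, M.~Parter, and G.~Schwartzman.
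Derandomizing local distributed algorithms under bandwidth restrictions. In \emph{DISC}, 2017.

\bibitem{CDP20} A.~Czumaj, P.~Davies, and M.~Parter.
Simple, deterministic, constant-round coloring in the congested clique. In \emph{PODC}, 2020.

\bibitem{FV23} S.~Forster and T.~de~Vos.
Brief announcement: The Laplacian paradigm in deterministic congested clique.
In \emph{PODC}, 2023.

\bibitem{GMW21} P.~Gawrychowski, S.~Mozes, and O.~Weimann.
A note on a recent algorithm for minimum cut. In \emph{SOSA}, 2021.

\bibitem{GN18} M.~Ghaffari and K.~Nowicki.
Congested clique algorithms for the minimum cut problem. In \emph{PODC}, 2018.

\bibitem{GN20} M.~Ghaffari and K.~Nowicki.
Massively parallel algorithms for minimum cut. In \emph{PODC}, 2020.

\bibitem{GNT20} M.~Ghaffari, K.~Nowicki, and M.~Thorup.
Faster algorithms for edge connectivity via random 2-out contractions. In \emph{SODA}, 2020.

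\bibitem{HLRW24} M.~Henzinger, J.~Li, S.~Rao, and D.~Wang.
Deterministic near-linear time minimum cut in weighted graphs. In \emph{SODA}, 2024.

\bibitem{Kar00} D.~R. Karger.
Minimum cuts in near-linear time. \emph{Journal of the ACM}, 47(1), 2000.

\bibitem{KS96} D.~R. Karger and C.~Stein.
A new approach to the minimum cut problem. \emph{Journal of the ACM}, 43(4), 1996.

\bibitem{KT19} K.~Kawarabayashi and M.~Thorup.
Deterministic edge connectivity in near-linear time. \emph{Journal of the ACM}, 66(1), 2019.

\bibitem{KM26} Y.~Kenneth-Mordoch.
Deterministic global minimum cut using $\tilde O(n^{3/2})$ cut queries.
arXiv:2610.23461, 2026.

\bibitem{KK25} Y.~Kenneth-Mordoch and R.~Krauthgamer.
Cut-query algorithms with few rounds. In \emph{ESA}, 2025.

\bibitem{Kor16} J.~H. Korhonen.
Deterministic MST sparsification in the congested clique. arXiv:1605.02022, 2016.

\bibitem{Len13} C.~Lenzen.
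Optimal deterministic routing and sorting on the congested clique. In \emph{PODC}, 2013.

\bib
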